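# A short proof of the inverse theorem for distributions without Abelian embeddings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bhangale, Khot, Liu and Minzer proved that if a distribution $\mu$ on $\Sigma_1\times\dots\times\Sigma_k$ has no Abelian embedding, then bounded functions that correlate under $\mu^{\otimes n}$ are noise stable. Their proof rests on two difficult inverse theorems for 3-wise correlations and gives a tower-type bound. We give a short, self-contained proof by induction from the trivial case $k=1$. It uses only Cauchy–Schwarz, Jensen's inequality and linear algebra. It also gives a stronger statement: a fixed power of the correlation is at most the noise stability at a fixed noise rate.

## 1. Introduction

Let $\mu$ be a distribution on a product $\Sigma_1\times\dots\times\Sigma_k$ of finite sets. Write $\Omega$ for its support, $\pi_i$ for the coordinate maps and $\mu_i$ for the marginals. We discard letters of probability zero. The distribution has **no Abelian embedding** if, for every Abelian group $\mathbb G$, all maps $\sigma_i:\Sigma_i\to\mathbb G$ satisfying
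$$\sigma_1(\omega_1)+\dots+\sigma_k(\omega_k)=0\qquad\text{for all }\omega\in\Omega$$
are constant. This property passes to the marginal on any set of coordinates: take $\sigma_i=0$ on the others.

A function is *1-bounded* if its values have modulus at most 1. For $f_i:\Sigma_i^n\to\mathbb C$ put
$$\Lambda(f_1,\dots,f_k)=\mathbb E_{(x_1,\dots,x_k)\sim\mu^{\otimes n}}\prod_{i=1}^k f_i(x_i),\qquad \operatorname{Stab}_\rho(f_i)=\langle f_i,T_\rho f_i\rangle_{\mu_i^{\otimes n}}.$$
Here $T_\rho$ independently keeps each coordinate with probability $\rho$ and otherwise resamples it from $\mu_i$.

### Previous results

Mossel [Mos] showed that a large correlation forces noise stability when $\Omega$ is connected under single-coordinate changes. Bhangale, Khot and Minzer [BKM1] conjectured that having no Abelian embedding is the necessary and sufficient condition. They proved this for $k=3$ in a 70-page paper [BKM2]. The general case is the main theorem of Bhangale, Khot, Liu and Minzer:

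> **Theorem** ([BKLM7, Theorem 1]). Suppose that $\mu$ has no Abelian embedding and that its atoms have probability at least $\alpha$. If $n$ is large and 1-bounded functions satisfy $|\Lambda(f_1,\dots,f_k)|\ge\varepsilon$, then $\operatorname{Stab}_{1-\delta}(f_i)\ge\delta$ for all $i$. Here $\delta=\exp(-\exp(\cdots\exp(\varepsilon^{-O_\alpha(1)})))$, with at most $k^{O(k)}$ exponentials.

Their proof takes [BKM2] as its base case. The inductive step uses the inverse theorem for pairwise-connected 3-ary distributions [BKLM6] to replace the functions, one at a time, by products of one-variable functions. To my knowledge, this is the only previous proof for general $k$ and the best previous bound. Minzer [Min] surveys the area, and the applications in [BBKLMM] and [BFKLS] use the theorem with this bound.

### What is new

**Theorem 1.** *For every $\alpha>0$ there is $C=C(\alpha)\ge1$ with the following property. Let $k\ge1$, and let $\mu$ be a distribution on $\Sigma_1\times\dots\times\Sigma_k$ with no Abelian embedding, whose atoms have probability at least $\alpha$. Then for all $n\ge0$, all 1-bounded $f_1,\dots,f_k$ and all $i$,*
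$$|\Lambda(f_1,\dots,f_k)|^{C}\le \operatorname{Stab}_{1-1/C}(f_i).\tag{1}$$

Since $\operatorname{Stab}_\rho$ increases with $\rho$, this gives the theorem of [BKLM7] for every $n$, with the polynomial bound
$$\delta=\varepsilon^C/C.$$

It also gives the low-degree form of that theorem. Let $f^{\le d}$ be the part of $f$ of degree at most $d$. For 1-bounded $f$ we have $\operatorname{Stab}_\rho(f)\le\|f^{\le d}\|_2^2+\rho^d$. So $|\Lambda|\ge\varepsilon$ implies
$$\|f_i^{\le d}\|_2^2\ge\varepsilon^C/2\qquad\text{for } d=\lceil C\ln(2/\varepsilon^C)\rceil .$$

Both dependences on $\varepsilon$ are optimal up to the value of $C$. For the weight, take $f_1\equiv\varepsilon$ and all other functions equal to 1. For the degree, let $\mu$ be the law of two uniform signs with correlation $1/2$, and let $f_1=f_2$ be a parity of $d$ variables, so that $\Lambda=2^{-d}$.

The proof uses no earlier inverse theorem, not even Mossel's. It needs no product functions, no Fourier expansion and no increment argument, and none of its parameters depends on $\varepsilon$. I do not estimate $C(\alpha)$, and I do not treat the further results of [BKLM7] on distributions that do have embeddings.

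### The idea

Consider tuples $(y^0,y^1,\dots,y^r)$ over some alphabet. If $y^0=y^p$ for some $p\ge1$, a **move at $p$** replaces these two entries by two copies of any one letter.

Suppose $D:\Sigma_k^n\to\mathbb C$ is a product of one-variable functions of modulus 1. Then $\overline{D(x^0)}D(x^1)\cdots D(x^r)$ is unchanged by moves in each of the $n$ coordinates. We use a weak form of this invariance directly, without ever showing that a function resembles a product. There are three steps.

1. Cauchy–Schwarz and the induction hypothesis give weak invariance with $r=1$ for a function that stands in for $f_k$ (Proposition 5).
2. Jensen's inequality passes from $r=1$ to any $r$ (Lemma 3).
3. There is a set $W\subseteq\Omega^{r+1}$ whose $k$-th projection is connected by moves, and whose other $k-1$ projections have no Abelian embedding (Lemma 4). On $W$ the $k$-th function drops out, and the induction hypothesis applies again (Proposition 6).

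Several ingredients have precedents. Changing the distribution by random restrictions is a standard tool of [BKM2, BKLM6, BKLM7]. The use of the dual function, Step 1 of Proposition 5, and the lattice view of embeddings all follow [BKLM7]. The quantity $\operatorname{Box}_s$ below is a relative of the swap norm of [BKLM6] and of the product test of Harrow and Montanaro [HM]. Collapsing the diagonal of a square to expose Abelian structure is familiar from commutator theory [FM].

## 2. Random restrictions

Maps act entrywise on tuples and strings, and they push forward measures and multisets. Between measures, $\le$ is the pointwise order. Between Hermitian forms or operators, $\preceq$ is the positive semidefinite (PSD) order. All spaces are finite-dimensional. We need two facts about Hermitian forms.

**(L1)** *If $-q\preceq p\preceq q$, then $-q^{\otimes n}\preceq p^{\otimes n}\preceq q^{\otimes n}$.* This follows by induction from the identity
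$$2(q\otimes q'\pm p\otimes p')=(q+p)\otimes(q'\pm p')+(q-p)\otimes(q'\mp p').$$

**(L2)** *If $p,q$ are PSD and $p$ vanishes wherever $q$ does, then $tp\preceq q$ for all small $t>0$.* Indeed, both forms descend to the quotient by the kernel of $q$, where $q$ is positive definite.

Let $m,\nu$ be distributions on a finite set $X$, and let $t>0$ satisfy $t\nu\le m$. A **$t\nu$-restriction** $R$ of $m^{\otimes n}$ treats the $n$ coordinates independently. Each coordinate is left free with probability $t$, and is fixed to the letter $x$ with probability $m(x)-t\nu(x)$. Let $J$ be the set of free coordinates. Filling them in according to $\nu^{\otimes J}$ produces a sample of $m^{\otimes n}$.

For $F:X^n\to\mathbb C$, let $F_R:X^J\to\mathbb C$ be the restricted function, and define
$$S_m(F;t\nu)=\mathbb E_R\,\big|\mathbb E_{\nu^{\otimes J}}F_R\big|^2 .$$
By Jensen's inequality,
$$|\mathbb E_{m^{\otimes n}}F|^2\le S_m(F;t\nu)\le\|F\|_\infty^2.\tag{2}$$
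We record four more properties.

**(S1)** $S_m(\,\cdot\,;t\nu)$ is the $n$-th tensor power of the PSD form
$$\phi\ \mapsto\ \sum_x\big(m(x)-t\nu(x)\big)|\phi(x)|^2+t\,|\mathbb E_\nu\phi|^2\ =\ \mathbb E_m|\phi|^2-t\operatorname{Var}_\nu\phi .$$
To see this, expand the tensor power of the two-term sum, which gives one term for each $J$. In particular, $S_m(F;t\nu)$ is convex in $F$, and $S_m(F;tm)=\operatorname{Stab}_{1-t}(F)$.

**(S2)** If $t'\nu'\le t\nu$, then $S_m(F;t\nu)\le S_m(F;t'\nu')$. This follows from (S1) and (L1), because $t\operatorname{Var}_\nu\phi=\min_{c\in\mathbb C}\sum_x t\nu(x)|\phi(x)-c|^2$ is monotone in the measure $t\nu$.

**(S3)** For any map $\pi$ on $X$, the image $\pi R$ is a $(t\,\pi\nu)$-restriction of $(\pi m)^{\otimes n}$. This is immediate from the definition.

**(S4)** If $s\theta\le\nu$, then $\mathbb E_R\,S_\nu(F_R;s\theta)=S_m(F;ts\theta)$. Indeed, a $t\nu$-restriction of $m^{\otimes n}$ followed by an $s\theta$-restriction of $\nu^{\otimes J}$ is a $ts\theta$-restriction of $m^{\otimes n}$.

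For $C\ge1$, call a distribution **$C$-good** if (1) holds for all $n$, all 1-bounded functions and all $i$. Call it **good** if it is $C$-good for some $C$. By (S2), increasing $C$ preserves (1). We use the induction hypothesis only through the next lemma.

**Lemma 2.** *Let $t\nu\le m$ on $X$. Let $\pi_j:X\to X_j$, for $1\le j\le\ell$, be maps whose joint law under $\nu$ is $C$-good. Then for all 1-bounded $F_j:X_j^n\to\mathbb C$ and all $i$,*
$$S_m\Big(\prod_j F_j\circ\pi_j\,;\ t\nu\Big)^{C}\le S_{\pi_im}\Big(F_i\,;\ \tfrac tC\,\pi_i\nu\Big).$$

*Proof.* Put $F=\prod_jF_j\circ\pi_j$. By Jensen's inequality, the left side is at most $\mathbb E_R|\mathbb E_{\nu^{\otimes J}}F_R|^{2C}$. By goodness and 1-boundedness, this is at most $\mathbb E_R\operatorname{Stab}_{1-1/C}\big((F_i)_{\pi_iR}\big)$, with stability taken under $\pi_i\nu$. That equals the right side by (S1), (S3) and (S4). ∎

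## 3. Two lemmas

The first lemma passes from two copies to many.

**Lemma 3.** *Let $H$ be a Hilbert space, let $A$ be a PSD operator on $H\otimes H$, and let $u,v\in H$ have norm at most 1. Number the factors of $H^{\otimes(r+1)}$ by $0,\dots,r$, and let $A_p$ denote $A$ acting on factors $0$ and $p$. Then*
$$\|A_r\cdots A_1(u\otimes v^{\otimes r})\|\ \ge\ \langle A(u\otimes v),u\otimes v\rangle^r .$$

*Proof.* Define a PSD operator $M$ on $H$ by $\langle Mg,h\rangle=\langle A(g\otimes v),h\otimes v\rangle$. Then
$$\langle A_r\cdots A_1(u\otimes v^{\otimes r}),\,u\otimes v^{\otimes r}\rangle=\langle M^ru,u\rangle\ge\langle Mu,u\rangle^r .$$
For the equality, note that $A_2,\dots,A_r$ do not touch factor 1. We may therefore pair that factor with $v$ immediately after applying $A_1$. This deletes the factor and replaces $u$ by $Mu$. Repeat for factors $2,\dots,r$.

The inequality is Jensen's inequality in an eigenbasis of $M$, using $\|u\|\le1$. The lemma follows by Cauchy–Schwarz, since $\|u\otimes v^{\otimes r}\|\le1$. ∎

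The second lemma constructs the set $W$.

**Lemma 4.** *Let $k\ge2$, and suppose that $\mu$ has no Abelian embedding. Then there are $r\ge2$ and a nonempty set $W\subseteq\Omega^{r+1}$ with the following properties.*

- **(W1)** *Every function on $\Sigma_k^{r+1}$ that is invariant under moves is constant on $\pi_kW$.*
- **(W2)** *For $w$ uniform in $W$, the law of $(\pi_1w,\dots,\pi_{k-1}w)$ has no Abelian embedding.*
- **(W3)** *There is $y\in\Sigma_1^r$ such that $(y,a)\in\pi_1W$ for every $a\in\Sigma_1$.*

*Proof.* **A sliding puzzle.** Let $Z$ be a multiset of $r-1$ letters from an alphabet $\Gamma$. An *arrangement* of $Z$ places its elements in distinct cells among $1,\dots,r$, leaving one cell empty. A *completion* of the arrangement writes one letter of $\Gamma$ both in the empty cell and in an extra cell $0$. Let $W(Z)\subseteq\Gamma^{r+1}$ be the set of all completions of all arrangements. It has two properties.

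(a) *A function on $W(Z)$ that is constant on the completions of each arrangement is constant.* Shifting a letter $c$ into the empty cell gives a new arrangement, and the old and new arrangements have the same completion by $c$. Such shifts connect all arrangements: one shift puts the empty cell anywhere, and three shifts exchange the contents of two occupied cells.

(b) *If $\pi:\Gamma\to\Gamma'$ is onto, then $\pi W(Z)=W(\pi Z)$.* This holds because both the arrangements and the completing letters can be lifted.

**Choosing the multisets.** Let $e_a$ denote the basis vector of a letter $a$. Let $\mathbb G$ be the quotient of $\bigoplus_i\mathbb Z^{\Sigma_i}$ by the subgroup
$$\{(\pi_1c,\dots,\pi_kc):c\in\mathbb Z^\Omega\}.$$
For $a\in\Sigma_i$, let $\sigma_i(a)\in\mathbb G$ be the class of $e_a$ in the $i$-th summand. These maps sum to zero on $\Omega$, so $\sigma_1$ is constant. Fix $b\in\Sigma_1$. Then for each $a\in\Sigma_1$ there is $c_a\in\mathbb Z^\Omega$ with
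$$\pi_1c_a=e_a-e_b,\qquad \pi_ic_a=0\quad(i\ge2).$$
In particular, the entries of $c_a$ sum to zero.

Choose an integer $N\ge1$ so large that all the vectors $Z_a=c_a+N\mathbf 1$ are nonnegative. They are multisets over $\Omega$ of the same size $r-1:=N|\Omega|$. For $i\ge2$, the multiset $\pi_iZ_a$ does not depend on $a$. Also $\pi_1Z_a=Y+e_a$, where $Y=N\pi_1\mathbf 1-e_b$ is a fixed multiset. Put
$$W=\bigcup_{a\in\Sigma_1}W(Z_a).$$
By (b),
$$\pi_iW=\pi_iW(Z_a)=W(\pi_iZ_a)\qquad\text{for all } i\ge2\text{ and all }a.\tag{3}$$

**Checking the properties.** Two completions of one arrangement differ by a move. So (W1) follows from (a) and (3) with $i=k$. Property (W3) follows from (b), with $y$ consisting of $b,b$ followed by a list of $Y$.

For (W2), let $\tau_1,\dots,\tau_{k-1}$ be maps into an Abelian group with $\sum_{i<k}\tau_i(\pi_iw)=0$ for all $w\in W$. Fix an arrangement of some $Z_a$, and let $w[\omega]$ be its completion by $\omega\in\Omega$. The value $\tau_i(\pi_iw[\omega])$ depends only on $\omega_i$, and these values sum to zero. Since $\mu$ has no Abelian embedding, each of them is independent of $\omega$.

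By (a), each $\tau_i\circ\pi_i$ is therefore constant on each $W(Z_a)$. For $2\le i<k$, equation (3) shows that $\tau_i$ is constant on all of $\pi_iW$. Since the sum vanishes, $\tau_1$ is constant on $\pi_1W$ as well. ∎

## 4. The inductive step

Throughout this section, fix $k\ge2$ and a $k$-ary distribution $\mu$ with no Abelian embedding and with atoms at least $\alpha$. **Assume that every $(k-1)$-ary distribution with no Abelian embedding is good.** Constants may depend on $\mu$, but never on $n$ or on the functions.

For a tuple $\mathbf f=(f_1,\dots,f_{k-1})$ of 1-bounded functions, define the 1-bounded *dual function*
$$D_{\mathbf f}(x)=\mathbb E_{\mu^{\otimes n}}\Big[\prod_{i<k}f_i(x_i)\ \Big|\ x_k=x\Big],\qquad x\in\Sigma_k^n .$$
For a restriction $R$ of $\mu^{\otimes n}$, let $\mathbf f|R$ be the tuple of restricted functions $(f_i)_{\pi_iR}$.

On $\Sigma_k^2$, let $U=\mu_k\otimes\mu_k$, and let $\Delta$ be the law of $(a,a)$ for $a\sim\mu_k$. If $0<s\le\alpha$, then $s\Delta\le U$. So for $u,v:\Sigma_k^n\to\mathbb C$ we may define
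$$\operatorname{Box}_s(u,v)=S_U(u\otimes v;\,s\Delta),$$
where $(u\otimes v)(x,x')=u(x)v(x')$ is regarded as a function on $(\Sigma_k^2)^n$.

We first bound the correlation by $\operatorname{Box}_s$, and then bound $\operatorname{Box}_s$ by noise stability.

**Proposition 5.** *There are $C_1\ge1$, $s\in(0,\alpha]$ and $\gamma\in(0,1)$ such that for all $n$ and all 1-bounded $f_1,\dots,f_k$,*
$$|\Lambda(f_1,\dots,f_k)|^{C_1}\le\mathbb E_{R,R'}\operatorname{Box}_s\big(\overline{D_{\mathbf f|R'}},\,D_{\mathbf f|R}\big).$$
*Here $(R,R')$ is a coupling of two $\gamma\mu$-restrictions of $\mu^{\otimes n}$ with the same free set.*

*Proof.* Write $D=D_{\mathbf f}$ and $\Lambda=\Lambda(f_1,\dots,f_k)$.

**Step 1: Cauchy–Schwarz and induction.** We have $|\Lambda|=|\mathbb E\,Df_k|\le\|D\|_2$ and $\|D\|_2^2=\Lambda(f_1,\dots,f_{k-1},\overline D)$. Put $h_i=f_i$ for $2\le i<k$, and put $h_k=\overline D$.

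Define a distribution $\xi$ on $\Omega^2$ as follows: sample $a\sim\mu_1$, and then take two independent samples of $\mu$ conditioned on having first coordinate $a$. Cauchy–Schwarz in $x_1$ removes $f_1$ and gives
$$|\Lambda|^4\le\mathbb E_{x_1}\Big|\mathbb E\Big[\prod_{i=2}^kh_i(x_i)\ \Big|\ x_1\Big]\Big|^2=\mathbb E_{\xi^{\otimes n}}\prod_{i=2}^k(h_i\otimes\overline{h_i})\circ\pi_i .$$

Let $\nu$ be the law of $(\omega,\omega)$ for $\omega\sim\mu$. Then $\alpha\nu\le\xi$, because $\xi(\omega,\omega)\ge\mu(\omega)^2$. Under $\nu$, the law of $(\pi_2,\dots,\pi_k)$ is a copy of a $(k-1)$-ary marginal of $\mu$, so it is $C$-good for some $C$. Put $\lambda=\pi_k\xi$ and $s=\alpha/C$. By (2) and Lemma 2,
$$|\Lambda|^{8C}\le S_\lambda(\overline D\otimes D;\,s\Delta).\tag{4}$$

**Step 2: replacing $\lambda$ by a mixture of $\Delta$ and $U$.** Regard a symmetric measure $\kappa$ on $\Sigma_k^2$ as the Hermitian form $\kappa[\phi]=\sum_{a,b}\kappa(a,b)\overline{\phi(a)}\phi(b)$. For $\omega\sim\mu$,
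$$\Delta[\phi]=\mathbb E|\phi(\omega_k)|^2,\qquad \lambda[\phi]=\mathbb E\big|\mathbb E[\phi(\omega_k)\mid\omega_1]\big|^2,\qquad U[\phi]=|\mathbb E\phi(\omega_k)|^2 .$$
The forms $\Delta-\lambda$ and $\Delta-U$ are PSD. If $(\Delta-\lambda)[\phi]=0$, then $\phi(\omega_k)$ equals a function of $\omega_1$ on $\Omega$. As $\mu$ has no Abelian embedding, $\phi$ is then constant, and so $(\Delta-U)[\phi]=0$. By (L2) there is $\gamma\in(0,1/3]$ with $\gamma(\Delta-U)\preceq\Delta-\lambda$. Equivalently,
$$\lambda\preceq\lambda':=(1-\gamma)\Delta+\gamma U .$$

Put $t=\gamma s$. Pointwise we have $t\Delta\le\lambda$ and $t\Delta\le\gamma U\le\lambda'$. Let $P=\lambda-t\Delta$ and $Q=\lambda'-t\Delta$. Then $-Q\preceq P\preceq Q$, because
$$Q-P=\lambda'-\lambda\succeq0,\qquad Q+P=\lambda+\gamma U+(1-\gamma-2t)\Delta\succeq0 .$$

For $J\subseteq[n]$ and $x,y\in\Sigma_k^J$, define $\phi_{x,y}(z)=D(x,z)\overline{D(y,z)}$ for $z\in\Sigma_k^{J^c}$. Expanding the square in the definition of $S$ gives
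$$\begin{aligned}
S_\lambda(\overline D\otimes D;t\Delta)&=\sum_Jt^{|J|}\sum_{z,z'}P^{\otimes J^c}(z,z')\,\Big|\mathbb E_{x\sim\mu_k^{\otimes J}}\,\overline{D(x,z)}D(x,z')\Big|^2\\
&=\sum_Jt^{|J|}\ \mathbb E_{x,y\sim\mu_k^{\otimes J}}\,P^{\otimes J^c}[\phi_{x,y}] .
\end{aligned}$$
The same formula holds with $\lambda',Q$ in place of $\lambda,P$. Hence (4), (S2) and (L1) give
$$|\Lambda|^{8C}\le S_\lambda(\overline D\otimes D;t\Delta)\le S_{\lambda'}(\overline D\otimes D;t\Delta).\tag{5}$$

**Step 3: restricting the original functions.** A $\gamma U$-restriction of $(\lambda')^{\otimes n}$ puts each coordinate in $J$ with probability $\gamma$. It fixes the remaining coordinates to $(z,z)$, where $z\sim\mu_k^{\otimes J^c}$. By (S4), the right side of (5) equals
$$\mathbb E_{J,z}\operatorname{Box}_s\big(\overline{D(\cdot,z)},\,D(\cdot,z)\big).$$

Given $(J,z)$, draw $\omega,\omega'$ independently from $\mu^{\otimes J^c}$, each conditioned on having $k$-th projection $z$. Then $R=(J,\omega)$ and $R'=(J,\omega')$ are $\gamma\mu$-restrictions of $\mu^{\otimes n}$. By the definition of the dual function, $D(\cdot,z)=\mathbb E[D_{\mathbf f|R}\mid J,z]$. Therefore
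$$\overline{D(\cdot,z)}\otimes D(\cdot,z)=\mathbb E\big[\,\overline{D_{\mathbf f|R'}}\otimes D_{\mathbf f|R}\ \big|\ J,z\big].$$
The convexity in (S1) now proves the proposition, with $C_1=8C$. ∎

**Proposition 6.** *For each $s\in(0,\alpha]$ there is $C_2\ge1$ such that for all $n$ and all tuples $\mathbf f,\mathbf g$ of 1-bounded functions,*
$$\operatorname{Box}_s(D_{\mathbf g},D_{\mathbf f})^{C_2}\le\operatorname{Stab}_{1-1/C_2}(f_1).$$

*Proof.* Write $\eta=\operatorname{Box}_s(D_{\mathbf g},D_{\mathbf f})\in[0,1]$. Take $r$ and $W$ from Lemma 4. Let $\nu$ be uniform on $W$, and let $m=\mu^{\otimes(r+1)}$.

**Step 1: an inequality in one coordinate.** Let $A$ be the self-adjoint operator on $L^2(\Sigma_k^2,U)$ defined by
$$\langle A\phi,\phi\rangle=\|\phi\|^2-s\operatorname{Var}_\Delta\phi .$$
By (S1), we have $0\preceq A\preceq I$ and
$$\eta=\langle A^{\otimes n}(D_{\mathbf g}\otimes D_{\mathbf f}),\,D_{\mathbf g}\otimes D_{\mathbf f}\rangle .$$

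Let $A_p$ be $A$ acting on factors $0$ and $p$ of $L^2(\Sigma_k^{r+1},\pi_km)$. Since $0\preceq A_p\preceq I$, the equality $\|A_p\psi\|=\|\psi\|$ forces $A_p\psi=\psi$. The functions fixed by $A$ are constant on the diagonal, so such a $\psi$ is invariant under moves at $p$.

Let $K:L^2(\Omega^{r+1},m)\to L^2(\Sigma_k^{r+1},\pi_km)$ be conditional expectation given $\pi_k$, and put
$$B=A_r\cdots A_1K .$$
Each factor is a contraction. If $\|B\phi\|=\|\phi\|$, then each factor in turn preserves the norm. So $\phi=\psi\circ\pi_k$ with $\psi=K\phi$, and $\psi$ is fixed by $A_1$, then by $A_2$, and so on. Thus $\psi$ is invariant under all moves, and by (W1) the function $\phi$ is constant on $W$.

In other words, $\operatorname{Var}_\nu\phi$ vanishes wherever the PSD form $\|\phi\|^2-\|B\phi\|^2$ does. By (L2) there is $t>0$ such that $t\nu\le m$ and
$$\|B\phi\|^2\le\mathbb E_m|\phi|^2-t\operatorname{Var}_\nu\phi\qquad\text{for all }\phi.\tag{6}$$

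**Step 2: tensor powers.** View a point of $(\Sigma_i^{r+1})^n$ as $r+1$ rows $x^0,\dots,x^r\in\Sigma_i^n$. Define
$$F_i=g_i\otimes f_i^{\otimes r}\quad(i<k),\qquad F=\prod_{i<k}F_i\circ\pi_i .$$
The rows are independent under $m^{\otimes n}$, so $K^{\otimes n}F=D_{\mathbf g}\otimes D_{\mathbf f}^{\otimes r}$. Also, $(A_p)^{\otimes n}$ is the operator $A^{\otimes n}$ acting on rows $0$ and $p$. Apply Lemma 3 to $A^{\otimes n}$, with $H=L^2(\Sigma_k^n,\mu_k^{\otimes n})$. Then apply (6), (L1) and (S1). This gives
$$\eta^{2r}\le\|B^{\otimes n}F\|^2\le S_m(F;t\nu).$$

**Step 3: induction on $W$.** By (W2), the law of $(\pi_1,\dots,\pi_{k-1})$ under $\nu$ is $C$-good for some $C$. Take $y$ from (W3), and let $\theta$ be the law of $(y,a)$ for $a\sim\mu_1$. Since $\theta$ is supported in $\pi_1W$, there is $c>0$ with $c\theta\le\frac tC\pi_1\nu$. Lemma 2 and (S2) give
$$\eta^{2rC}\le S_{\pi_1m}\big(F_1;\tfrac tC\pi_1\nu\big)\le S_{\pi_1m}(F_1;c\theta).$$

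Once a $c\theta$-restriction has been chosen, filling in the free coordinates according to $\theta$ varies only the last row. So in
$$F_1=g_1(x^0)f_1(x^1)\cdots f_1(x^r),$$
all factors except the last are constants of modulus at most 1. By (S3), the last row undergoes a $c\mu_1$-restriction of $\mu_1^{\otimes n}$. Hence
$$S_{\pi_1m}(F_1;c\theta)\le S_{\mu_1}(f_1;c\mu_1)=\operatorname{Stab}_{1-c}(f_1).$$
Take $C_2=\max(2rC,1/c)$. ∎

## 5. Proof of Theorem 1

**Every distribution with no Abelian embedding is good.** We use induction on $k$. For $k=1$, inequality (2) gives $|\mathbb Ef_1|^2\le\operatorname{Stab}_{1/2}(f_1)$.

Let $k\ge2$. The conjugate of a dual function is the dual function of the conjugate tuple. So Proposition 5, Jensen's inequality and Proposition 6 give
$$\begin{aligned}
|\Lambda(f_1,\dots,f_k)|^{C_1C_2}&\le\mathbb E_{R,R'}\operatorname{Box}_s\big(\overline{D_{\mathbf f|R'}},D_{\mathbf f|R}\big)^{C_2}\\
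&\le\mathbb E_R\operatorname{Stab}_{1-1/C_2}\big((f_1)_{\pi_1R}\big)\\
&=\operatorname{Stab}_{1-\gamma/C_2}(f_1).
\end{aligned}$$
The last step uses (S3) and (S4). This proves (1) for $i=1$, with $C=\max(C_1C_2,\,C_2/\gamma)$. Relabelling the coordinates handles each other $i$, and we take the largest of the $k$ constants.

**The constant depends only on $\alpha$.** If $|\Sigma_i|=1$, then $f_i$ is a constant, and (1) holds for this $i$ whenever $C\ge2$. Deleting such a coordinate cannot decrease $|\Lambda|$. So we may assume that every alphabet has at least two letters.

The coordinates then induce distinct partitions of $\Omega$. Otherwise a nonconstant function of one coordinate would equal a function of another, which is an Abelian embedding. Since $|\Omega|\le1/\alpha$, there are only finitely many possible pairs $(k,\Omega)$, up to renaming letters. Hence there is $C_0=C_0(\alpha)$ such that the uniform distribution $\nu$ on each possible $\Omega$ is $C_0$-good.

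Finally, $\alpha^2\mu\le\alpha\nu\le\mu$. So (2), Lemma 2 and (S2) give
$$|\Lambda(f_1,\dots,f_k)|^{2C_0}\le S_{\mu_i}\big(f_i;\tfrac{\alpha}{C_0}\pi_i\nu\big)\le\operatorname{Stab}_{1-\alpha^2/C_0}(f_i).$$
Theorem 1 follows with $C=2C_0/\alpha^2$. ∎
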